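\documentclass[]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ahat}{\hat{A}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\String}{String}

\begin{document}
\title{Central Extensions of Finite Groups and the Non-Existence of a Monster Manifold}
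\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hirzebruch's prize question asks for a 24-dimensional string manifold with Witten genus $\Delta\cdot(j-744)$, and for an action of the Monster on it which would explain Monstrous Moonshine geometrically. Mahowald and Hopkins showed that the manifold exists. We show that the action does not: on a connected manifold with this Witten genus, every action of the Monster by homeomorphisms is trivial. Changing the constant $744$ does not rescue the idea. No action on a connected 24-manifold which is compatible with a string structure produces the Moonshine module, even up to trivial representations. Both results come from a sharp vanishing theorem for the mod $p$ characteristic numbers of manifolds with an action of a central extension of finite $p$-groups. It applies to continuous actions, in every dimension and at every prime.
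\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

One of the aims of string geometry is to account for modular forms, and for their refinements in the cohomology theory $tmf$, by means of finite-dimensional geometric objects. Schommer-Pries \cite{SP11} showed that the structure group of the subject is such an object. He constructed $\String(n)$ as a finite-dimensional smooth 2-group, and classified the central extensions of a compact Lie group $G$ by $[pt/S^1]$ in terms of $H^3_{SM}(G;S^1)\cong H^4(BG;\Z)$. These extensions are also the natural symmetry groups of string manifolds.

The best known extension of this kind with $G$ finite comes from Moonshine. The Monster $\M$ acts on the Moonshine module with an anomaly, which is a class of order 24 in $H^4(B\M;\Z)$ \cite{JF19}. Since the early days of elliptic genera it has been hoped that the Moonshine module also has a finite-dimensional source, namely a string manifold on which the Monster acts. In this paper we show that no connected manifold of the proposed kind exists.

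\subsection*{What is a Monster Manifold?}

Let $M$ be a closed spin manifold of dimension 24 and let $T$ be its complexified tangent bundle. Write $\Ahat(M,E)$ for the index of the Dirac operator twisted by $E$. The {\em Witten genus} of $M$ is the power series
\begin{equation*}
W(M)=\Ahat\Big(M,\bigotimes_{n\geq1}\Sym_{q^n}(T-24)\Big)=\Ahat(M)+\big(\Ahat(M,T)-24\Ahat(M)\big)q+\cdots.
\end{equation*}
If $p_1(M)=0$, this is a modular form of weight 12 \cite{Zagier88, HBJ92}, and so it is determined by its first two coefficients. Let $\Delta=q\prod(1-q^n)^{24}$ and $J=j-744=q^{-1}+196884q+\cdots$. Then
\begin{equation*}
W(M)=\Delta\cdot\big(\Ahat(M)\,J+\Ahat(M,T)\big).
\end{equation*}

We call $M$ a {\em prize manifold} if $p_1(M)=0$, $\Ahat(M)=1$ and $\Ahat(M,T)=0$. Such a manifold has $W(M)=\Delta J$. The indices of its twisted Dirac operators are the coefficients of $J$; for instance $\Ahat(M,\Sym^2T)=196884$. These numbers are also the dimensions of the graded pieces of the Moonshine module \cite{FLM88}. If $\M$ acted on $M$, each index would become a virtual representation of $\M$, and taking the trace of $g\in\M$ would give a power series $W_g(M)$. The hope is that
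\begin{equation}\label{EqnMoonshine}
W_g(M)=\Delta\cdot T_g \qquad\text{for all } g\in\M,
\end{equation}
where $T_g$ is the McKay--Thompson series of $g$ \cite{CN79, Borcherds92}.

This is the motivation for Hirzebruch's prize question \cite{HBJ92}, which has two parts. Does a prize manifold exist? Is there one on which the Monster acts? Mahowald and Hopkins \cite{MH02} answered the first part affirmatively, and string bordism in dimension 24 is now well understood \cite{HH24}. The second part is recorded as an open problem by Borcherds \cite{Borcherds01} and by Gannon \cite{Gannon06}, and we know of no later solution. It is a question about connected manifolds, since otherwise one could let $\M$ act trivially on a prize manifold and adjoin a free orbit of spheres.

\subsection*{The Structure and Results of this Paper}

Our first result answers the second part of the question negatively. It makes no assumption on the representations which occur, and the action need not be differentiable.

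\begin{theorem}\label{ThmPrize}
Let $M$ be a closed, connected, oriented, smooth 24-manifold on which the Monster acts non-trivially by homeomorphisms. Then all Pontryagin numbers of $M$ are divisible by 13, and
\begin{equation*}
\Ahat(M,T)\equiv24\,\Ahat(M)\pmod{13}.
\end{equation*}
In particular, every continuous action of the Monster on a connected prize manifold is trivial.
\end{theorem}

One might suspect that only the normalization $j-744$ is at fault. Changing the constant term adds trivial representations to the Moonshine module, which does no harm to its interest. Our second result rules out this repair. It concerns {\em string actions} (Definition \ref{DefStringAction}). These include the actions which preserve a string structure up to a central extension of 2-groups, and all smooth actions of $\M$ on 3-connected manifolds with $p_1=0$.

\begin{theorem}\label{ThmMoonshine}
Let $M$ be a closed spin 24-manifold with a string action of the Monster which maps each component to itself. If $g\in\M$ is an involution of class $2A$, then
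\begin{equation*}
W_1(M)-W_g(M)\neq\Delta\cdot(J-T_g).
\end{equation*}
Hence there is no power series $f$ such that $W_g(M)=\Delta\cdot T_g+f$ for all $g\in\M$.
\end{theorem}

Both theorems follow from a general result on transformation groups. Let $G$ be a finite $p$-group and $Z\subset G$ a central subgroup of order $p$. Let $t$ be the polynomial generator of $H^*(BZ;\F_p)$. Its degree is $\epsilon=1$ if $p=2$ and $\epsilon=2$ if $p$ is odd. The {\em index} $\delta(G,Z)$ of this central extension is the least $k>0$ such that $t^k$ is restricted from $BG$. For the Heisenberg group $p^{1+2d}_+$ and its center, the index is $p^d$.

\begin{theorem}\label{ThmVanishing}
Let $G$ act continuously on a closed topological manifold $M$ of dimension $N$, preserving an orientation if $p$ is odd. Suppose that $Z$ fixes no component of $M$ pointwise, and that
\begin{equation*}
N<\epsilon\cdot\delta(G,Z).
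\end{equation*}
Then every class in $H^N_G(M;\F_p)$ evaluates to zero on the fundamental class of $M$. In particular, for smooth actions and odd $p$, all Pontryagin numbers of $M$ are divisible by $p$.
\end{theorem}

The bound on $N$ is sharp for all Heisenberg groups (Example \ref{ExampleSharp}). Theorem \ref{ThmPrize} uses the subgroup $13^{1+2}_+$ of the Monster, for which the bound reads $24<26$. Theorem \ref{ThmMoonshine} uses a subgroup $5^{1+4}_+$ which commutes with $g$, and evaluates the Witten genus at an elliptic curve which is supersingular at 5.

In Section \ref{SecFixed} we review fixed sets and localization, and compute the index of a Heisenberg group. In Section \ref{SecVanishing} we prove Theorem \ref{ThmVanishing}. The Monster enters in Section \ref{SecMonster}, which ends with the variants of the question that our results leave open.

\subsection*{Origins of the Method}

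For elementary abelian groups, it is classical that a characteristic number prime to $p$ forces a fixed point \cite{CF64}; see \cite{Browder87} for abelian $p$-groups. In algebraic geometry, Haution \cite{Haution19} proved such a fixed point theorem for an arbitrary $p$-group acting on a smooth projective variety of dimension less than $p$. This is an algebraic counterpart of the case of $p^{1+2}_+$ above, and it is the closest result that we know. The principle that a central extension of large index cannot be realized in small dimension is due to Karpenko and Merkurjev \cite{KM08}, in their computation of the essential dimension of $p$-groups. We do not use either theorem. Our proof combines the localization theorem with the coaction of a central subgroup on equivariant cohomology. That coaction was exploited by Broto and Henn \cite{BH93} and by Kuhn \cite{Kuhn07}.

\section{Fixed Sets and Central Extensions}\label{SecFixed}

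\subsection{Integration and Localization}

In this section and the next we fix a prime $p$. Cohomology is \v{C}ech cohomology, with coefficients in $\F_p$ unless others are shown, and orientations are taken over $\F_p$. For a $G$-space $X$ we write $H^*_G(X)=H^*(X\times_GEG)$. If $Z$ is cyclic of order $p$, then $H^*(BZ)$ is $\F_2[t]$ for $p=2$ and $\Lambda(s)\otimes\F_p[t]$ for odd $p$, with $s$ of degree one. When $p=2$ we put $s=0$.

If $G$ acts on a closed oriented $N$-manifold $M$ preserving the orientation, integration along the fiber of $M\times_GEG\to BG$ gives a map
\begin{equation*}
\int_M:H^k_G(M)\to H^{k-N}(BG).
\end{equation*}
It is $H^*(BG)$-linear and commutes with restriction to subgroups. For $k=N$ it restricts a class to $M$ and evaluates it on the fundamental class.

The following facts are standard. For a smooth action, $F$ below is a submanifold and $e_F$ is the equivariant Euler class of its normal bundle. A reader who is interested only in smooth actions may skip the proof.

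\begin{proposition}\label{PropLocalization}
Let $G$ be a finite $p$-group acting continuously on a closed oriented $N$-manifold $M$, preserving the orientation. Let $Z\subset G$ be a central subgroup of order $p$ which fixes no component of $M$ pointwise.
\begin{enumerate}
\item The fixed set $M^Z$ has finitely many components. Each component $F$ is a compact orientable cohomology manifold over $\F_p$ of dimension less than $N$. In particular $H^k(F)=0$ for $k>\dim F$.
\item Orient $F$, and let $c$ be its codimension. For each subgroup $K\subset G$ preserving $F$ there is an $H^*_K(M)$-linear Gysin map $i_!:H^k_K(F)\to H^{k+c}_K(M)$, compatible with restriction to subgroups. We write $e_F=i_!(1)|_F$ and $\int_F=\int_M\circ\, i_!$.
\item The class $e_F$ is invertible in $H^*_Z(F)[t^{-1}]$. For $u\in H^*_Z(M)$ we have
\begin{equation}\label{EqnLocalization}
\int_Mu=\sum_F\int_F\frac{u|_F}{e_F}\qquad\text{in } H^*(BZ)[t^{-1}].
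\end{equation}
The terms of this sum do not depend on the orientations of the $F$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is Smith theory; see \cite[Chap.~V]{Borel60}. The inequality $\dim F<N$ holds because a closed cohomology submanifold of full dimension is open, and hence is a component of $M$.

By Poincar\'e duality for $M$ and $F$ \cite[Chap.~V]{Bredon97}, the sheaves of local cohomology of $M$ with support in $F$ vanish outside degree $c$, where we get the constant sheaf $\F_p$. The $p$-group $K$ can only act trivially on $\F_p$, so the same is true for the Borel constructions. This gives a Thom isomorphism $H^k_K(F)\cong H^{k+c}_K(M,M\setminus F)$, compatible with restriction to subgroups. Forgetting the support defines $i_!$. The class $i_!(a)$ restricts to $e_F\cdot a$ on $F$, and to zero on the other components of $M^Z$.

The localization theorem \cite[Chap.~3]{AP93} says that restriction to the fixed set is an isomorphism on $H^*_Z(-)[t^{-1}]$. For the pair $(M,M\setminus F)$ it says that multiplication by $e_F$ is an isomorphism. For $M$ itself it gives $u=\sum_Fi_!(u|_F/e_F)$, since the two sides agree on $M^Z$. Now apply $\int_M$. Changing the orientation of $F$ multiplies $i_!$ and $e_F$ by the same scalar.
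\end{proof}

\subsection{The Index of a Central Extension}

\begin{definition}
Let $Z$ be a central subgroup of order $p$ in a finite group $G$. The {\em index} $\delta(G,Z)$ is the least $k>0$ such that $t^k$ lies in the image of the restriction map
\begin{equation*}
H^*(BG)\to H^*(BZ)/(s)=\F_p[t].
\end{equation*}
\end{definition}

\begin{example}[Split Extensions]
If $G=Z\times G'$ the index is one, and Theorem \ref{ThmVanishing} says nothing about manifolds of dimension two or more.
\end{example}

\begin{example}[Heisenberg Groups]
The group $Q=p^{1+2d}_+$ is the set $\F_p^d\times\F_p^d\times\F_p$ with the product
\begin{equation*}
(a,b,c)(a',b',c')=(a+a',\,b+b',\,c+c'+a\cdot b').
\end{equation*}
Its center is $Z=\{(0,0,c)\}$. It has a representation $V$ of dimension $p^d$ on which $Z$ acts by a non-trivial character. This representation is complex for odd $p$ and real for $p=2$.
\end{example}

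\begin{lemma}\label{LmaHeisenberg}
The index of $Q=p^{1+2d}_+$ with respect to its center is $p^d$.
\end{lemma}

\begin{proof}
The top Chern class of $V$ (the top Stiefel--Whitney class if $p=2$) restricts to a non-zero multiple of $t^{p^d}$. So the index is at most $p^d$.

For the other inequality consider the elementary abelian normal subgroup $A=\{(0,b,c)\}$. Modulo nilpotent elements its cohomology is $\F_p[y_1,\dots,y_d,t]$, where the $y_i$ correspond to the coordinates of $b$ and $t$ corresponds to $c$. Conjugation by $(a,0,0)$ fixes the $y_i$ and sends $t$ to $t+\sum a_iy_i$. A class on $BQ$ therefore restricts to a polynomial $f$ which is invariant under $t\mapsto t+\ell$ for each of the $p^d$ linear forms $\ell$ in the $y_i$.

The polynomial $\lambda=\prod_\ell(t+\ell)$ is invariant, and is monic of degree $p^d$ in $t$. Divide $f$ by $\lambda$. By uniqueness, the quotient and the remainder are invariant. The remainder has degree less than $p^d$ in $t$ and takes the same value at the $p^d$ points $t=\ell$, so it is independent of $t$. By induction on the degree, $f$ is a polynomial in $\lambda$ and the $y_i$. Restriction to $Z$ sends the $y_i$ to zero and $\lambda$ to $t^{p^d}$.
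\end{proof}

\begin{example}[Subgroups of the Monster]\label{ExampleMonster}
The Monster contains the following Heisenberg groups \cite{ATLAS}.
\begin{equation*}
\begin{array}{c|ccccc}
Q&2^{1+24}_+&3^{1+12}_+&5^{1+6}_+&7^{1+4}_+&13^{1+2}_+\\ \hline
\epsilon\cdot\delta(Q,Z)&4096&1458&250&98&26
\end{array}
\end{equation*}
We need one more subgroup. The centralizer of an involution of class $2A$ is a double cover of the Baby Monster, and the Baby Monster contains $5^{1+4}_+$ \cite{ATLAS}. A subgroup of odd order lifts to a double cover. So an involution of class $2A$ commutes with a copy of $5^{1+4}_+$, for which $\epsilon\cdot\delta=50$.
\end{example}

\section{The Vanishing Theorem}\label{SecVanishing}

\subsection{Translation by the Center}

Let $G$, $Z$ and $M$ be as in Theorem \ref{ThmVanishing}. Throughout this subsection $F$ is a component of $M^Z$ which is preserved by $G$. We will show that its term in (\ref{EqnLocalization}) vanishes for classes which come from $H^N_G(M)$. The reason is that $Z$ is central and acts trivially on $F$, so that $G$-equivariant classes on $F$ can be translated in the variable $t$.

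We work modulo $s$. Since $Z$ acts trivially on $F$, we have $H^*_Z(F)/(s)=H^*(F)[t]$, and we write elements of this ring as polynomials $a(t)$. The map $\int_F$ becomes a map $H^*(F)[t]\to\F_p[t]$. It is $\F_p[t]$-linear, and for reasons of degree it sends $H^*(F)$ to $\F_p$. Define graded subrings
\begin{equation*}
\cA=\operatorname{im}\big(H^*_G(F)\to H^*(F)[t]\big),\qquad R=\operatorname{im}\big(H^*(BG)\to\F_p[t]\big).
\end{equation*}
Integration commutes with restriction, so
\begin{equation}\label{EqnIntegralInR}
\int_F\cA\subset R.
\end{equation}

The Euler class is $G$-equivariant, so it gives an element $e(t)\in\cA$. This element is homogeneous and is invertible in $H^*(F)[t,t^{-1}]$, so its component in $H^0(F)[t]$ is non-zero. After changing the orientation of $F$ by a scalar, we may assume that $e(t)$ is monic in $t$, say of degree $r$.

\begin{lemma}\label{LmaTranslate}
If $a(t)\in\cA$, then $a(t+x)\in\cA[x]$, where $x$ is a new variable of degree $\epsilon$.
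\end{lemma}

\begin{proof}
Since $Z$ is central, multiplication $G\times Z\to G$ is a homomorphism. Through it $G\times Z$ acts on $F$, with the second factor acting trivially. This gives a map
\begin{equation*}
H^*_G(F)\to H^*_{G\times Z}(F)=H^*_G(F)\otimes H^*(BZ).
\end{equation*}
Let $x$ be the polynomial generator of the last factor. Restrict from $G$ to $Z$, and discard the exterior generators. The result is the map induced by the addition $Z\times Z\to Z$, which is the substitution $t\mapsto t+x$.
\end{proof}

For $a\in H^*(F)[t]$ put
\begin{equation*}
I(a)=\int_F\frac{a(t)}{e(t)}\in\F_p[t,t^{-1}].
\end{equation*}
The map $I$ is $\F_p[t]$-linear and lowers degrees by $N$.

\begin{lemma}\label{LmaLowDegree}
If $a\in\cA$ is homogeneous of degree less than $N$, then $I(a)=0$.
\end{lemma}

\begin{proof}
By homogeneity, either $I(a)=0$ or $I(a)=c\,t^{-k}$ with $c\in\F_p$ and $\epsilon k=N-\deg a$. In the second case $0<k<\delta(G,Z)$, by the hypothesis on $N$.

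The substitution $t\mapsto t+x$ extends to a ring homomorphism
\begin{equation*}
H^*(F)[t,t^{-1}]\to H^*(F)[t](\!(x^{-1})\!),
\end{equation*}
which commutes with $\int_F$. By Lemma \ref{LmaTranslate}, both $a(t+x)$ and $e(t+x)$ lie in $\cA[x]$. The latter is monic of degree $r$ in $x$, so it is invertible in $\cA(\!(x^{-1})\!)$. Using (\ref{EqnIntegralInR}) we obtain
\begin{equation*}
c\,(t+x)^{-k}=\int_F\frac{a(t+x)}{e(t+x)}\ \in\ R(\!(x^{-1})\!).
\end{equation*}
Write $k=mk'$, where $m$ is a power of $p$ and $k'$ is prime to $p$. In characteristic $p$,
\begin{equation*}
(t+x)^{-k}=x^{-k}\big(1+t^mx^{-m}\big)^{-k'}=x^{-k}-k'\,t^m\,x^{-k-m}+\cdots.
\end{equation*}
Hence $c\,k'\,t^m\in R$. But $0<m\leq k<\delta(G,Z)$, so $t^m\notin R$. It follows that $c=0$.
\end{proof}

\begin{lemma}\label{LmaTopDegree}
If $a\in\cA$ is homogeneous of degree $N$, then $I(a)=0$.
\end{lemma}

\begin{proof}
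By Lemma \ref{LmaTranslate} we may write $a(t+x)=\sum_{j\geq0}a_j(t)x^j$, where $a_j\in\cA$ has degree $N-\epsilon j$ and $a_0=a$. Setting $x=-t$ gives
\begin{equation*}
a(0)=a(t)+\sum_{j\geq1}(-t)^ja_j(t).
\end{equation*}
The left-hand side lies in $H^N(F)$, which is zero because $\dim F<N$. So $a$ is an $\F_p[t]$-linear combination of the $a_j$ with $j\geq1$, and Lemma \ref{LmaLowDegree} applies to each of them.
\end{proof}

\subsection{Vanishing of Characteristic Numbers}

\begin{proof}[Proof of Theorem \ref{ThmVanishing}]
Let $u\in H^N_G(M)$. Its value on the fundamental class can be computed after restricting to $Z$, and so it is given by (\ref{EqnLocalization}), which we read modulo $s$.

The group $G$ permutes the components of $M^Z$. An element $g\in G$ acts on $M$ by an orientation preserving homeomorphism which commutes with $Z$, and the induced automorphism of $H^*_Z(M)$ fixes the restriction of $u$. Hence the terms of (\ref{EqnLocalization}) for $F$ and for $gF$ are equal. Since $G$ is a $p$-group, an orbit with more than one component contributes zero modulo $p$. A component $F$ which is preserved by $G$ contributes $I(u|_F)$, and this is zero by Lemma \ref{LmaTopDegree}.

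If the action is smooth, then $TM\times_GEG$ is a vector bundle over $M\times_GEG$, and its Pontryagin classes extend those of $M$. This gives the last statement.
\end{proof}

For continuous actions we need a replacement for the equivariant tangent bundle.

\begin{corollary}\label{CorTopological}
In the situation of Theorem \ref{ThmVanishing}, with the action only assumed continuous:
\begin{enumerate}
\item If $p=2$, all Stiefel--Whitney numbers of $M$ vanish.
\item If $p=13$ and $M$ is a smooth 24-manifold, all Pontryagin numbers of $M$ are divisible by 13.
\end{enumerate}
\end{corollary}

\begin{proof}
The bundle $M\times_GEG\to BG$ has a vertical tangent microbundle, which extends the tangent microbundle of $M$. Its Stiefel--Whitney classes extend those of $M$, and this proves (1).

For (2), the vertical microbundle is classified by a map to $BSTop$. It suffices to know that the mod 13 Pontryagin classes of degree at most 24 are pulled back along $BSO\to BSTop$. The fiber of this map is $Top/O$. Its homotopy groups are $\Z/2$ in degree 3, zero in the other degrees below 7, and the groups $\Theta_i$ of homotopy spheres in degrees $i\geq7$ \cite{KS77}.

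These groups are finite, and they have no 13-torsion for $i\leq25$. Indeed, by \cite{KM63}, $\Theta_i$ is an extension of a subgroup of the cokernel of the $J$-homomorphism by $bP_{i+1}$. In this range the odd primes which divide the order of some $bP_{i+1}$ are $7$, $23$, $31$, $73$, $89$, $127$ and $691$. The only 13-torsion in these stable stems is in degree 23, and it lies in the image of $J$. So $BSO\to BSTop$ is an isomorphism on mod 13 cohomology through degree 24.
\end{proof}

\begin{example}[Sharpness]\label{ExampleSharp}
Let $Q=p^{1+2d}_+$. For odd $p$, it acts on the projective space $\mathbb{P}(V\oplus\C)$, and its center acts non-trivially. The dimension of this manifold is exactly $\epsilon\cdot\delta(Q,Z)=2p^d$. The hyperplane bundle is equivariant, and the top power of its Chern class evaluates to one. For $p=2$ the real projective space $\mathbb{P}(V\oplus\R)$ has the same properties. So the inequality in Theorem \ref{ThmVanishing} cannot be relaxed.
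\end{example}

\section{The Monster in Dimension 24}\label{SecMonster}

\subsection{Hirzebruch's Prize Question}

The Monster is a non-abelian simple group. So a non-trivial action on a connected manifold is effective, and preserves any orientation. In particular the center of each Heisenberg subgroup acts non-trivially. Example \ref{ExampleMonster} now gives the following restrictions.

\begin{corollary}
Suppose the Monster acts smoothly and non-trivially on a closed connected $N$-manifold $M$. If $N<4096$, then $M$ bounds an unoriented manifold. If $M$ is oriented, its Pontryagin numbers are divisible by 3 if $N<1458$, by 5 if $N<250$, by 7 if $N<98$, and by 13 if $N<26$.
\end{corollary}

As usual we write $\pm x_i$ for the Chern roots of $T$, and put $s_k=\sum x_i^{2k}$. This is a polynomial in the Pontryagin classes with integer coefficients, and $s_1=p_1$.

\begin{proof}[Proof of Theorem \ref{ThmPrize}]
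Apply Corollary \ref{CorTopological} to the subgroup $13^{1+2}_+$. It shows that all Pontryagin numbers of $M$ are divisible by 13.

The Chern character of $T-24$ is $\sum_{k\geq1}2s_k/(2k)!$, which has no term of degree zero. Therefore
\begin{equation*}
\Ahat(M,T)-24\Ahat(M)=\sum_{k=1}^{6}\frac{2}{(2k)!}\,\big\langle s_k\,\Ahat_{6-k},[M]\big\rangle,
\end{equation*}
where $\Ahat_j$ is the part of the $\Ahat$-class in degree $4j$. The factorials here are at most $12!$, which is prime to 13. The classes $\Ahat_j$ which occur have $j\leq5$. They are determined by the series
\begin{equation*}
\frac{x/2}{\sinh(x/2)}=\Big(\sum_{i\geq0}\frac{(x/2)^{2i}}{(2i+1)!}\Big)^{-1}
\end{equation*}
through degree $x^{10}$, and in that range its coefficients lie in $\Z_{(13)}$. So $\Ahat(M,T)-24\Ahat(M)$ is a $\Z_{(13)}$-linear combination of Pontryagin numbers, and it lies in $13\Z_{(13)}$. For a prize manifold this number is $-24$.
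\end{proof}

\begin{example}[Multiples]
The obstruction is arithmetic rather than rational. Let $M$ be a connected prize manifold. The connected sum of $M$ with enough copies of $S^1\times S^{23}$ has a connected Galois cover with group $\M$. This cover is a spin manifold with $p_1=0$ and a free action of the Monster. Its Witten genus is $|\M|\cdot\Delta J$.
\end{example}

\subsection{String Actions}

Let a finite group $G$ act on a spin manifold $M$ and on its spin structure. The equivariant tangent bundle then has a class $\frac{p_1}{2}\in H^4_G(M;\Z)$, which is the obstruction to an equivariant string structure. Requiring this class to vanish would be too strict, since Moonshine is anomalous. One should allow $G$ to act on the string structure through the 2-group extension classified by some $\alpha\in H^4(BG;\Z)$ \cite{SP11}. In that case $\frac{p_1}{2}$ is the pull-back of $\pm\alpha$. We need only the following weaker condition.

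\begin{definition}\label{DefStringAction}
A {\em string action} of $G$ on a closed spin manifold $M$ is a smooth action, together with a lift to the spin structure, such that the class $p_1(TM\times_GEG)\in H^4_G(M;\Z)$ is pulled back from $H^4(BG;\Z)$.
\end{definition}

This implies that $p_1(M)=0$, since a class from $BG$ restricts to zero on the fiber.

\begin{example}[3-Connected Manifolds]
Suppose that $M$ is 3-connected and $p_1(M)=0$. The Serre spectral sequence gives an exact sequence $H^4(BG;\Z)\to H^4_G(M;\Z)\to H^4(M;\Z)$, so the condition on $p_1$ is automatic. The Monster is perfect and has trivial Schur multiplier, so it lifts uniquely to the spin structure. Hence every smooth action of $\M$ on $M$ is a string action.
\end{example}

\begin{lemma}\label{LmaDivide}
For a string action of the Monster there is a class $w\in H^{12}_\M(M;\Z)$ such that the equivariant class $s_3$ equals $5w$.
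\end{lemma}

\begin{proof}
Johnson-Freyd and Treumann \cite{JFT19} show that $H^4(B\M;\Z)$ is the sum of $\Z/24$ and a finite 2-group. In particular it is finite of order prime to 5, and so the equivariant class $s_1$ vanishes modulo 5. The Steenrod operation $P^1$ sends $x^2$ to $2x^6$ for $x$ of degree two, so $P^1s_1=2s_3$ in $H^*(BSO;\F_5)$. Hence $s_3$ vanishes modulo 5. An integral class which vanishes modulo 5 is divisible by 5.
\end{proof}

\subsection{The Witten Genus at a Supersingular Curve}

We recall the fixed point formula for the Witten genus; see \cite{HBJ92}. Let $q=e^{2\pi i\tau}$, and let $\sigma$ and $\wp$ be the Weierstrass functions of the lattice $2\pi i(\Z+\tau\Z)$. For this lattice $g_2=E_4/12$ and $\Delta=g_2^3-27g_3^2$. Put $e_1=\wp(\pi i)$ and
\begin{equation*}
\Phi(x)=(e^{x/2}-e^{-x/2})\prod_{n\geq1}\frac{(1-q^ne^x)(1-q^ne^{-x})}{(1-q^n)^2}=e^{-G_2x^2}\sigma(x),
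\end{equation*}
where $G_2$ is the Eisenstein series of weight two. Comparing zeros and poles gives
\begin{equation}\label{EqnWp}
\wp(y)-e_1=\left(\frac{\Phi(y+\pi i)}{\Phi(y)\,\Phi(\pi i)}\right)^2.
\end{equation}
Expanding both sides at $y=-\pi i$ shows that $\Phi(\pi i)^{-4}=\frac12\wp''(\pi i)=3e_1^2-g_2/4$.

Suppose that $g$ acts on $M$ and on its spin structure, with $g^2=1$. Each component $Y$ of $M^g$ is orientable and has even codimension $2r$ \cite{BT89}. Let $\pm x_i$ be the Chern roots of its tangent bundle, and $\pm y_j$ those of its normal bundle $\nu$. The Lefschetz formula of Atiyah and Singer \cite{AS68} expresses $W_g(M)$ as a sum of local terms
\begin{equation*}
W_Y=\zeta_Y\int_Y\prod_i\frac{x_i}{\Phi(x_i)}\prod_{j=1}^r\frac{1}{\Phi(y_j+\pi i)},
\end{equation*}
where $\zeta_Y$ is a root of unity. These are holomorphic functions of $\tau$. They depend only on a neighborhood of $Y$ and on the action of $g$ on its spin structure. So two components which are interchanged by a symmetry commuting with $g$ have equal local terms.

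Now assume that $p_1(M)=0$. Then $\sum x_i^2+\sum y_j^2=0$, and the factors involving $G_2$ cancel. Using (\ref{EqnWp}) we obtain
\begin{equation}\label{EqnLocalTerm}
W_Y=\zeta_Y\,\Phi(\pi i)^{-r}\int_Y\ \prod_{x}\frac{x}{\sigma(x)}\ \prod_{j=1}^r\big(y_j^2\wp(y_j)-e_1y_j^2\big)^{-1/2}.
\end{equation}
Here $x$ runs over all of the $x_i$ and the $y_j$, and the square roots have constant term one.

Let $\rho=e^{2\pi i/3}$. The elliptic curve with $\tau=\rho$ has $j=0$, and it is supersingular at 5. Let $\cO$ be the integral closure of $\Z_{(5)}$ in $\C$.

\begin{proposition}\label{PropSupersingular}
Let $M$ be a closed connected spin 24-manifold with a non-trivial string action of the Monster. If $g$ is the identity or an involution of class $2A$, then
\begin{equation*}
W_g(M)(\rho)\in5\cO\cdot\Delta(\rho).
\end{equation*}
\end{proposition}

\begin{proof}
At $\tau=\rho$ we have $g_2=0$ and $g_3=4e_1^3\neq0$. Hence
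\begin{equation*}
\Delta(\rho)=-432\,e_1^6,\qquad\Phi(\pi i)^{-4}=3e_1^2.
\end{equation*}
The Laurent expansion of $\wp$, and the identity $\wp=-(\log\sigma)''$, give
\begin{equation*}
\wp(x)=\frac1{x^2}+\frac{e_1^3x^4}{7}+\frac{e_1^6x^{10}}{637}+\cdots,\qquad
\log\frac{x}{\sigma(x)}=\frac{e_1^3x^6}{210}+\frac{e_1^6x^{12}}{84084}+\cdots.
\end{equation*}
Of these denominators, only 210 is divisible by 5, and Lemma \ref{LmaDivide} removes this factor. Indeed, through cohomological degree 24 the integrand of (\ref{EqnLocalTerm}) is the restriction to $Y$ of
\begin{equation*}
1+\frac{e_1^3w}{42}+e_1^6\Big(\frac{w^2}{3528}+\frac{s_6}{84084}\Big),
\end{equation*}
multiplied by
\begin{equation*}
\prod_{j=1}^r\Big(1-e_1y_j^2+\frac{e_1^3y_j^6}{7}+\frac{e_1^6y_j^{12}}{637}\Big)^{-1/2}.
\end{equation*}
The binomial series for the exponent $-1/2$ has coefficients in $\Z[1/2]$. So the part of the integrand in degree $4k\leq24$ is $e_1^k$ times a polynomial over $\Z_{(5)}$ in $w$, $s_6$ and the Pontryagin classes of $\nu$.

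The dimension of $Y$ is $24-2r$. If $r$ is odd then $W_Y=0$. If $r$ is even, we take $k=6-r/2$ and find
\begin{equation}\label{EqnValue}
W_Y(\rho)=\zeta'_Y\,3^{r/4}\,e_1^6\,\big\langle v_Y,[Y]\big\rangle,
\end{equation}
where $\zeta'_Y$ is a root of unity and $v_Y$ is such a polynomial. In particular $W_Y(\rho)\in\cO\cdot e_1^6$.

By Example \ref{ExampleMonster}, there is a subgroup $Q\cong5^{1+4}_+$ which commutes with $g$. It permutes the components of $M^g$. An orbit with more than one component has size divisible by 5, and so it contributes an element of $5\cO\cdot e_1^6$.

Suppose then that $Q$ preserves $Y$. Since $Q$ has odd order, it preserves the orientations of $Y$ and $\nu$. The classes $w$ and $s_6$ and the Pontryagin classes of $\nu$ are all $Q$-equivariant. So the reduction of $v_Y$ modulo 5 extends to a class $\tilde v\in H^{24-2r}_Q(Y;\F_5)$. The equivariant Gysin map of $Y\subset M$ sends $\tilde v$ to a class in $H^{24}_Q(M;\F_5)$, whose value on $[M]$ is $\langle v_Y,[Y]\rangle$ modulo 5. The center of $Q$ acts non-trivially on the connected manifold $M$, and $24<50$. By Theorem \ref{ThmVanishing}, this value is zero. So (\ref{EqnValue}) lies in $5\cO\cdot e_1^6$ in this case as well. Since 432 is prime to 5, the proposition follows.
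\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMoonshine}]
If the Monster acts trivially on a component of $M$, then it acts on the spin structure there through a homomorphism $\M\to\{\pm1\}$, which is trivial. Such a component contributes nothing to $W_1(M)-W_g(M)$. Proposition \ref{PropSupersingular} applies to each of the other components. Hence
\begin{equation*}
\frac{W_1(M)(\rho)-W_g(M)(\rho)}{\Delta(\rho)}\in5\cO.
\end{equation*}

We compare this with Moonshine. Let $h=(\eta(\tau)/\eta(2\tau))^{24}$. Then \cite{CN79}
\begin{equation*}
T_{2A}=h+24+\frac{4096}{h},\qquad j=\frac{(h+256)^3}{h^2}.
\end{equation*}
Since $j(\rho)=0$, we have $h(\rho)=-256$. Therefore $T_{2A}(\rho)=-248$, while $J(\rho)=-744$. The difference $J(\rho)-T_{2A}(\rho)=-496$ is an integer prime to 5, and so it does not lie in $5\cO$.
\end{proof}

\subsection{Concluding Remarks}

Theorem \ref{ThmPrize} also has a supersingular interpretation. The only supersingular $j$-invariant in characteristic 13 is $j=5$. When $p_1(M)=0$, the congruence in that theorem says exactly that $W(M)/\Delta$ vanishes at this point modulo 13. The function $j-744$ does not vanish there. The obstruction at 13 can be removed by changing the constant term. The obstruction at 5 cannot, because it applies to $W_1$ and $W_{2A}$ at once, and these would require different constants.

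Two variants of the question are not settled here. The first allows disconnected manifolds and asks for (\ref{EqnMoonshine}). By Theorem \ref{ThmMoonshine}, a string action with this property must permute the components non-trivially. Since every proper subgroup of $\M$ has index greater than $9\cdot10^{19}$ \cite{ATLAS}, the manifold must have at least that many components. We do not know whether such a manifold exists. The second variant gives up Moonshine, and asks only for a non-trivial action on a connected string 24-manifold with $\Ahat(M)=1$. For this we have only necessary conditions, such as $\Ahat(M,T)\equiv11\pmod{13}$.

Finally, our results do not conflict with the expectation that the Moonshine module, with its action of the Monster 2-group, defines a class in twisted equivariant elliptic cohomology. They show that such a class cannot be represented by a connected 24-dimensional manifold.

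\end{document}
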